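\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{The Optimal Exponent for Triple Products in Special Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how dense a subset $A$ of $\SL_n(\F_q)$ must be to guarantee that
$A^3=\SL_n(\F_q)$. By the `Gowers trick' of Nikolov and Pyber, a density of order
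$q^{-(n-1)/3}$ is enough, while the stabiliser of a line shows that $q^{-n}$ is not. We
prove that the second exponent is the correct one: if $n$ is large enough in terms of
$\eps>0$, and $q$ is any prime power, then every set $A$ of density at least
$q^{-(1-\eps)n}$ satisfies $A^3=\SL_n(\F_q)$. The same holds for any product of three
translates of $A$. For three unrelated sets, the exponent $1/3$ cannot be improved.

The proof adapts the junta method for linear maps of Ellis, Kindler and Lifshitz. We break
three translates of $A$ into pseudorandom pieces, and show that one piece of each can be
restricted to cosets of a common, slightly smaller, special linear group, in which
hypercontractivity applies.
\end{abstract}

\section{Introduction}

Covering problems form a large part of the combinatorics of finite groups. Such a problem
asks how big a subset $A$ of a group $G$ must be before every element of $G$ is a product of
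a prescribed number of elements of $A$. Two factors are too few, even at constant density,
since $A$ can be disjoint from $A^{-1}$. (For normal subsets, see the recent examples of
Sheinfeld \cite{sheinfeld}.) The first interesting case is therefore that of three factors.

Gowers \cite{gowers} showed that if every nontrivial representation of $G$ has dimension at
least $D$, then any three sets $A,B,C\subset G$ with $|A||B||C|>|G|^3/D$ contain a solution
of $ab=c$. Nikolov and Pyber \cite{np} observed that such sets even satisfy $ABC=G$; see
also \cite{bnp}. This `Gowers trick' has become a standard tool in the study of growth and
of word maps. For $G=\SL_n(\F_q)$ and $G=\PSL_n(\F_q)$, it shows that $A^3=G$ whenever the
density of $A$ exceeds a constant multiple of $q^{-(n-1)/3}$. On the other hand, the
stabiliser of a line is a proper subgroup of density greater than $q^{-n}$.

In alternating groups, Gowers' bound was improved by Eberhard \cite{eberhard} and then by
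Keevash, Lifshitz and Minzer \cite{klm}, who showed that three subsets of $A_n$ of density
greater than $100\sqrt{(\log n)/n}$ contain a solution of $ab=c$. In $\SL_n(\F_q)$, Evra,
Kindler and Lifshitz \cite{evkl} proved that $ABC=G$ for much sparser sets, provided that
all three are `global', a pseudorandomness condition recalled below. For arbitrary subsets
of $\SL_n(\F_q)$, we know of no published improvement on the exponent $1/3$.

In this paper we determine the correct exponent as $n\to\infty$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $n_0=n_0(\eps)$ with the following property. Let $n\geq n_0$,
let $q$ be a prime power, let $G=\SL_n(\F_q)$, and let $A\subset G$ satisfy
$$|A|\geq q^{-(1-\eps)n}|G|.$$
Then $AgAhA=G$ for all $g,h\in G$. In particular, $A^3=G$.
\end{theorem}

Thus the largest density of a set with $A^3\neq G$ is $q^{-n+o(n)}$, uniformly in $q$: up to
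the error term, no set does better than a subgroup. By taking preimages, the same follows
for $\PSL_n(\F_q)$. We do not determine the lower-order term, and our method says nothing
when $n$ is small.

It matters that the three factors are translates of one set. In
Section~\ref{sec:extremal} we give three different sets, each of density at least
$q^{-n/3-2}/4$, whose product is not $G$. Hence no argument which sees only the three
densities can improve the exponent $1/3$.

We deduce Theorem~\ref{thm:main} from the following restriction theorem. Given a
decomposition $V=U\oplus W$, we regard $\SL(W)$ as the subgroup of $\SL(V)$ that preserves
$W$ and fixes $U$ pointwise. Indices $i$ and $j$ are always taken modulo $3$.

\begin{theorem}\label{thm:restrict}
For all $\eps,\zeta\in(0,1)$ there are $n_0,k_0$ with the following property. Let $V=\F_q^n$
with $n\geq n_0$, let $A\subset\SL(V)$ have density at least $q^{-(1-\eps)n}$, and let
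$g_1,g_2,g_3\in\SL(V)$. Then there are a decomposition $V=U\oplus W$ with $\dim U\leq k_0$,
and elements $h_1,h_2,h_3\in\SL(V)$, such that each of the three sets $h_{i+1}^{-1}g_iAh_i$
contains a $\zeta$-global subset of $\SL(W)$.
\end{theorem}

Globalness is defined in Definition~\ref{defn:global}. Roughly, it says that fixing a few
rows and columns of a matrix does not greatly raise the density of the set.

The plan of the proof comes from the work of Ellis, Kindler and Lifshitz \cite{ekl} on
forbidden intersections of linear maps, which builds on the junta method of
\cite{df,kl}; see \cite{kls} for later progress on that problem. They fix boundedly many rows
and columns until two families become quasiregular, extend the two restrictions to a common
domain, and finish with hypercontractivity and a spectral bound. We do the same for three
sets. The difficulty is now in the middle step, since the three restrictions must be
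extended to maps whose composite is the identity. If $a_1$ is prescribed to send $x$ to $y$,
and $a_3$ to send $w$ to $x$, then $a_2$ has to send $y$ to $w$, and it may be unable to.

We overcome this by separating three reasons for which $A$ can be small: constraints on the
images of a few fixed vectors, constraints on their preimages, and everything else. (The
first two correspond to the stars and inverse stars of \cite{klm}.) Completing a triangle
$(x,y,w)$ involves the first kind of constraint on $a_1$, the second on $a_3$, and the third
on $a_2$. As all three elements come from translates of $A$, we pay for the density of $A$
once instead of three times. This is the source of the improved exponent.

Section~\ref{sec:reg} contains the regularity lemma. It borrows the iteration behind the
strong regularity lemma \cite{afks}, and the extraction of a kernel from the theory of
spread approximations \cite{kz}. In Section~\ref{sec:fourier} we show that a pseudorandom
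set keeps its density under a well-spread random restriction. We prove
Theorem~\ref{thm:restrict} in Section~\ref{sec:proof}, and Theorem~\ref{thm:main} in
Section~\ref{sec:extremal}. The only substantial results that we quote are two theorems of
\cite{evkl}, stated in Section~\ref{sec:fourier}.

\subsection*{Some notation and definitions}

We write $V=\F_q^n$, $N=q^n$ and $G=\SL(V)$, and $\mu$ is the uniform probability measure on
$G$. The notation $X\lesssim Y$ means $X\leq q^{O(1)}Y$. Here, and in the word `bounded',
constants depend only on $\eps$ and $\zeta$. We always take $n$ to be large in terms of these
two parameters, so a factor $q^{O(1)}$ is smaller than any fixed positive power of $N$. We
fix a nontrivial additive character $\psi$ of $\F_q$.

\begin{defn}\label{defn:global}
Let $V_0,W_0$ be vector spaces over $\F_q$, and let $I\leq V_0$ and $J\leq W_0^*$. A
\emph{cell of type $(I,J)$} in $\Hom(V_0,W_0)$ is a translate of
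$$\{M:\ MI=0,\ \xi\circ M=0\text{ for all }\xi\in J\}.$$
Its \emph{order} is $\dim I+\dim J$. A nonempty set $H\subset\End(W)$ is
\emph{$\zeta$-global} if, for every $d$, its density in each cell of order $d$ is at most
$q^{\zeta d\dim W}$ times its density in $\End(W)$.
\end{defn}

To treat rows and columns together, put $\widehat V=V\oplus V^*$. The group $G$ acts on
$\widehat V$ by $a(x,\xi)=(ax,\xi\circ a^{-1})$, preserving the form
$\langle(x,\xi),(x',\xi')\rangle=\xi(x')+\xi'(x)$. A vector of $\widehat V$ is \emph{pure}
if it lies in $V$ or in $V^*$. Subspaces of $\widehat V$ are always assumed to be
\emph{graded}, that is, of the form $U=U^+\oplus U^-$ with $U^+\leq V$ and $U^-\leq V^*$.
Linear maps between graded spaces are assumed to preserve the grading. In particular, there
are exactly $N^{\dim U}$ linear maps $U\to\widehat V$.

\begin{defn}
A \emph{restriction} is a map $\rho=a|_U$, where $a\in G$ and $U\leq\widehat V$. Its
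\emph{order} is $|\rho|=\dim U$, and its \emph{coset} is $C(\rho)=\{b\in G:b|_U=\rho\}$. For
$B\subset G$, we write $\mu_\rho(B)=|B\cap C(\rho)|/|C(\rho)|$.
\end{defn}

For any injective linear map $\rho:U\to\widehat V$ that preserves the form, let
$$E(\rho)=\{M\in\End(V):\ Mx=\rho x\ \ \forall x\in U^+,\quad
(\rho\xi)\circ M=\xi\ \ \forall\xi\in U^-\}.$$
The two sets of equations are consistent, so $E(\rho)$ is a translate of
$\Hom(V/U^+,\ker\rho U^-)$. If $\rho$ is a restriction of bounded order, then
$C(\rho)=G\cap E(\rho)$ and
\begin{equation}\label{eq:size}
|E(\rho)|/(4q)\leq|C(\rho)|\leq|E(\rho)|,\qquad
N^{-|\rho|}\lesssim\mu(C(\rho))\lesssim N^{-|\rho|}.
\end{equation}
To see this, translate so that $\rho$ is the identity on $U$, and put $W'=\ker U^-$. The
determinant of a uniform $M\in E(\rho)$ equals that of the map it induces on
$W'/(W'\cap U^+)$. This map is uniformly distributed, and
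$|\SL_r(\F_q)|\geq q^{r^2}/(4q)$ for all $r\geq1$.

\section{A regularity lemma for three translates}\label{sec:reg}

Fix $\eps,\zeta,A,g_1,g_2,g_3$ as in Theorem~\ref{thm:restrict}, and set
$$\eta=\eps/20,\qquad p=\lceil64/\eps\rceil,\qquad
\gamma=\min\{\eta^2/(18p),\ \zeta/20\},\qquad F(L)=\lceil26L/\gamma+3/\zeta\rceil.$$

We use three measures of how tightly a set $B\subset G$ can be covered by cosets. Let
$$S_+(B,L)=\min_{\dim U\leq L}\mu\Big(\bigcup_{a\in B}C(a|_U)\Big),\qquad
S_-(B,L)=S_+(B^{-1},L),$$
and let $S(B,L)$ be the least value of $\sum_\rho\mu(C(\rho))$ over all families of
restrictions of order at most $L$ whose cosets cover $B$. All three quantities lie in
$[\mu(B),1]$, and none of them increases when $B$ shrinks or $L$ grows.

\begin{lem}\label{lem:stable}
There are a set $B\subset A$ with $\mu(B)\geq N^{-1+17\eta}$, and a bounded integer
$L\geq1$, such that for every $B'\subset B$:
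\begin{enumerate}
\item[(i)] if $\mu(B')\geq N^{-\eta^2}\mu(B)$, then
$S_\pm(B',F(L))\geq N^{-\eta}S_\pm(B,L)$ for both signs;
\item[(ii)] if $\mu(B')\geq\mu(B)/2$, then $S(B',F(L))\geq N^{-\gamma}S(B,L)$.
\end{enumerate}
\end{lem}
\begin{proof}
Start with $(B,L)=(A,1)$. Whenever some $B'$ violates (i) or (ii), replace $(B,L)$ by
$(B',F(L))$. After at most $2/\eta+1$ steps of the first kind and $1/\gamma+1$ of the
second, we still have $\mu(B)\geq N^{-3\eta}\mu(A)\geq N^{-1+17\eta}$. In particular,
$S_+$, $S_-$ and $S$ all exceed $1/N$. But more than $2/\eta$ steps of the first kind, or
more than $1/\gamma$ of the second, would push one of them below $1/N$. So the process stops
earlier.
\end{proof}

The regularity lemma provides a random piece $P_i$ of each translate $g_iA$, lying in the
coset of a restriction $\rho_i$. The domain and image of $\rho_i$ contain fixed subspaces
$Z_i$ and $Z_{i+1}$ respectively, and are otherwise well spread.

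\begin{prop}[Regularity lemma]\label{prop:reg}
There are numbers $c\in(0,1/p]$ with $1/c$ bounded, $s\in[1/N,1]$ and
$\Lambda_+,\Lambda_-\geq1$, subspaces $Z_i\leq\widehat V$, graded spaces $R_i$, and random
pairs $(P_i,\rho_i)$ with $P_i\subset g_iA\cap C(\rho_i)$, such that the following hold for
$i=1,2,3$.
\begin{enumerate}
\item[(a)] We always have $Z_i\leq\dom\rho_i$ and $Z_{i+1}\leq\im\rho_i$. The sum
$D_i=Z_i+\rho_i^{-1}Z_{i+1}$ is direct, and $\dom\rho_i/D_i\cong R_i$ as graded spaces.
Moreover, $\sum_i(\dim Z_i+\dim R_i)\leq13/c$.

\item[(b)] We always have $\mu_{\rho_i}(P_i)\geq sN^{-9\gamma}$, and
\begin{align*}
\mu_\tau(P_i)&\leq2sN^\gamma&&\text{for all restrictions $\tau$ with }|\tau|\leq26/c+3/\zeta,\\
\mu_\tau(P_i)&\leq2N^{c(|\tau|-|\rho_i|)}\mu_{\rho_i}(P_i)&&\text{for all restrictions $\tau$ extending }\rho_i.
\end{align*}

\item[(c)] For every $Y\leq\widehat V$, each of the events
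$$\{Y\leq\dom\rho_i,\ Y\cap D_i=0\},\qquad\{Y\leq\im\rho_i,\ Y\cap\rho_iD_i=0\}$$
has probability $\lesssim N^{-(pc/2)\dim Y}$.

\item[(d)] The map $y_i:=\rho_i|_{Z_i}$ takes each value with probability
$\lesssim\Lambda_+N^{-\dim Z_i}$, and the map $w_i:=\rho_i^{-1}|_{Z_{i+1}}$ takes each value
with probability $\lesssim\Lambda_-N^{-\dim Z_{i+1}}$. Moreover,
$\Lambda_+\Lambda_-\lesssim N^{1-\eps/2}$.

\item[(e)] Writing $\omega_i=\rho_i|_{D_i}$, we have
$$\Lambda_+\Lambda_-\sum_\omega\max_{x,x'}
\Pr[\omega_i=\omega,\ x\in\dom\rho_i,\ \rho_ix=x']\lesssim N^{-\eps/2},$$
where the maximum is over pure vectors $x,x'$ with $x\notin\dom\omega$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $B$ and $L$ from Lemma~\ref{lem:stable}. Write $\beta=\mu(B)$, $S_\pm=S_\pm(B,L)$ and
$S=S(B,L)$, and put
$$c=\gamma/L,\qquad s=\beta/S,\qquad\Lambda_\pm=N^{2\eta}/S_\pm.$$
Note that $26/c+3/\zeta\leq F(L)$. Let $U_+$ and $U_-$ be subspaces attaining the minima
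that define $S_+$ and $S_-$.

\medskip\noindent\emph{Step 1: images and preimages are nearly independent.}
Let $\Omega$ be the set of $a\in G$ such that $aU_+\cap U_-=0$, the map $a|_{U_+}$ is
attained by some element of $B$, and so is the map $a^{-1}|_{U_-}$. By \eqref{eq:size},
there are $\lesssim S_+N^{\dim U_+}$ possibilities for the first map and
$\lesssim S_-N^{\dim U_-}$ for the second. Each pair that occurs in $\Omega$ defines a
restriction of order $\dim U_++\dim U_-$. Hence $\mu(\Omega)\lesssim S_+S_-$. The elements
with $aU_+\cap U_-\neq0$ have measure $\lesssim1/N$, which is much less than $\beta$.
Therefore
\begin{equation}\label{eq:omega}
\beta/2\leq\mu(\Omega)\lesssim S_+S_-.
\end{equation}
In particular, $\Lambda_+\Lambda_-\lesssim N^{4\eta}/\beta\leq N^{1-\eps/2}$.

\medskip\noindent\emph{Step 2: deleting unusually dense parts.}
Starting from $B$, look for a restriction $\tau$ with $|\tau|\leq F(L)$ in whose coset the
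remaining set has density greater than $2sN^\gamma$. Delete the remaining elements of that
coset, and repeat for as long as possible. The cosets used have total measure less than
$N^{-\gamma}S$. By Lemma~\ref{lem:stable}(ii), less than half of $B$ is deleted. We are left
with $B_0\subset B$ such that
\begin{equation}\label{eq:flat}
\mu(B_0)\geq\beta/2,\qquad\mu_\tau(B_0)\leq2sN^\gamma\quad\text{whenever }|\tau|\leq F(L).
\end{equation}
The same bounds hold for the translates $g_iB_0$.

\medskip\noindent\emph{Step 3: an extremal choice of pieces.}
A \emph{configuration} consists of subspaces $Z_i\geq U_++g_{i-1}U_-$ and of families
$\mathcal P_i$ of \emph{pieces} $(P,\rho)$, for $i=1,2,3$. We require the sets $P$ in
$\mathcal P_i$ to be nonempty, pairwise disjoint subsets of $g_iB_0$, with
$P\subset C(\rho)$, $Z_i\leq\dom\rho$ and $Z_{i+1}\leq\im\rho$. For a piece in
$\mathcal P_i$, define
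$$\ell(\rho)=|\rho|-\dim(Z_i+\rho^{-1}Z_{i+1}),\qquad
v(P,\rho)=\mu(P)\big(\mu_\rho(P)N^{-c\ell(\rho)}\big)^p.$$
Let $\Phi_i$ be the sum of $v$ over $\mathcal P_i$, and let $z=\sum_i\dim Z_i$. We choose a
configuration that maximises
$$\Theta=N^{-pcz/2}\,\Phi_1\Phi_2\Phi_3.$$

We will use the following \emph{refinement}. Suppose that $Z_i$ is enlarged to $Z_i+Y$.
Split each piece of $\mathcal P_i$ according to the value of $a|_Y$, and each piece of
$\mathcal P_{i-1}$ according to the value of $a^{-1}|_Y$, extending the restrictions
accordingly. No value of $\ell$ increases. Since
$\mu(P)\mu_\rho(P)^p=\mu(C(\rho))\mu_\rho(P)^{p+1}$, convexity shows that neither $\Phi_i$
nor $\Phi_{i-1}$ decreases.

For a lower bound on $\Theta$, cover $g_iB_0$ by cosets of order at most $L$ and of total
measure at most $S$, and assign each element to one coset containing it. By H\"older's
inequality, the resulting pieces satisfy
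$\sum\mu(P)\mu_\rho(P)^p\geq\mu(B_0)^{p+1}/S^p\gtrsim\beta s^p$. Refining from $Z_i=0$ to
$Z_i=U_++g_{i-1}U_-$ gives a configuration with $z\leq6L$, in which every piece has
$\ell\leq L$. As $cL=\gamma$, the maximum satisfies
\begin{equation}\label{eq:theta}
\Theta\gtrsim(\beta s^p)^3N^{-6p\gamma}.
\end{equation}

Now consider the maximising configuration. Since $\Phi_i\leq\beta$ and $s\geq1/N$,
\eqref{eq:theta} gives $z\leq7/c$. The pieces with $\ell>2/c$ contribute at most
$\beta N^{-2p}$ to $\Phi_i$. The others have order at most $9/c$, so that
$\mu_\rho(P)\leq2sN^\gamma$ by \eqref{eq:flat}. Thus $\Phi_i\lesssim\beta s^pN^{p\gamma}$
for each $i$, and so, by \eqref{eq:theta} again,
\begin{equation}\label{eq:phi}
\Phi_i\gtrsim\beta s^pN^{-8p\gamma}.
\end{equation}

Draw $(P_i,\rho_i)$ from $\mathcal P_i$, choosing each piece with probability $v/\Phi_i$. By
\eqref{eq:phi}, the probability that $\ell(\rho_i)>2/c$ or
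$\mu_{\rho_i}(P_i)<sN^{-9\gamma}$ is $\lesssim N^{-p\gamma}$. Also, since
$9p\gamma\leq\eta^2/2$ and the pieces are disjoint, every $X\subset G$ satisfies
\begin{equation}\label{eq:dom}
\Pr[P_i\subset X,\ \ell(\rho_i)\leq2/c]\lesssim N^{\eta^2/2}\,\mu(X\cap g_iB)/\beta.
\end{equation}

\medskip\noindent\emph{Step 4: consequences of maximality.}
Let $(P,\rho)$ be a piece, and let $\tau$ extend $\rho$, with $|\tau|=|\rho|+d$. Suppose that
$C(\tau)$ contains a proportion $t>0$ of $P$, and write
$\mu_\tau(P)=rN^{cd}\mu_\rho(P)$. Replace the piece by $(P\cap C(\tau),\tau)$ and
$(P\setminus C(\tau),\rho)$, omitting the latter if it is empty. As
$\ell(\tau)\leq\ell(\rho)+d$, this multiplies its contribution to $\Phi_i$ by at least
$tr^p+(1-t)^{p+1}$. By maximality this factor is at most $1$, so $r^p\leq p+1$ and $r\leq2$.
This is the last inequality in (b). The one before it follows from \eqref{eq:flat}.

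Next, let $\pi$ be the probability of the first event in (c). Enlarge $Z_i$ to $Z_i+Y$, keep
only those pieces of $\mathcal P_i$ for which the event holds, and refine
$\mathcal P_{i-1}$. For each piece kept, $\ell$ drops by $\dim Y$, while $z$ grows by at most
$\dim Y$. So $\Theta$ is multiplied by at least $\pi N^{(pc/2)\dim Y}$, and maximality gives
the bound in (c). For the second event, enlarge $Z_{i+1}$ and refine $\mathcal P_{i+1}$
instead.

\medskip\noindent\emph{Step 5: discarding atypical pieces.}
Call a restriction $y$ with domain $Z_i$ \emph{heavy} if $\mu_y(g_iB)>\beta N^\eta/S_+$. The
cosets of the heavy restrictions have total measure less than $N^{-\eta}S_+$. As
$\dim Z_i\leq F(L)$, Lemma~\ref{lem:stable}(i) shows that they contain a proportion less
than $N^{-\eta^2}$ of $g_iB$. By \eqref{eq:dom}, the probability that $\ell(\rho_i)\leq2/c$
and $y_i$ is heavy is $\lesssim N^{-\eta^2/2}$. We define heavy values of $w_i$ in the same
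way, using $(g_iB)^{-1}$ and $S_-$, and obtain the same bound. Finally, the elements $a$
with $aZ_i\cap Z_{i+1}\neq0$ have measure $\lesssim1/N$. By \eqref{eq:dom}, the probability
that $\ell(\rho_i)\leq2/c$ and the sum $D_i$ is not direct is $\lesssim N^{-\eta}$.

Hence, with probability at least $1/2$, we have $\ell(\rho_i)\leq2/c$ and
$\mu_{\rho_i}(P_i)\geq sN^{-9\gamma}$, neither $y_i$ nor $w_i$ is heavy, and $D_i$ is
direct. Condition on this event, and then on the most likely pair of dimensions of the two
graded parts of $\dom\rho_i/D_i$. This multiplies probabilities by a bounded factor, so (a),
(b) and (c) hold. Since the heavy values have been excluded, (d) follows from
\eqref{eq:dom} and \eqref{eq:size}.

For (e), the same two estimates give
$$\Pr[\omega_i=\omega,\ x\in\dom\rho_i,\ \rho_ix=x']\lesssim
N^{\eta^2/2}\,\frac{\mu(C(\omega))}{N\beta}.$$
The cosets $C(\omega)$ that occur are pairwise disjoint. They lie in $g_i\Omega$, because
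$Z_i\geq U_+$ and $Z_{i+1}\geq g_iU_-$, and $D_i$ is direct. By \eqref{eq:omega}, the
left-hand side of (e) is therefore
$$\lesssim\frac{N^{4\eta}}{S_+S_-}\cdot\frac{N^{\eta^2/2}S_+S_-}{N\beta}
\leq N^{-12\eta}\leq N^{-\eps/2}.\qedhere$$
\end{proof}

\section{Fourier analytic tools}\label{sec:fourier}

The characters of the additive group $\Hom(V_0,W_0)$ are the functions
$u_X(M)=\psi(\operatorname{tr}(XM))$, for $X\in\Hom(W_0,V_0)=V_0\otimes W_0^*$. For a
function $f=\sum_X\hat f(X)u_X$, we write $f^{=d}$ for the part of the sum over those $X$ of
rank $d$. The next two results strengthen and apply the hypercontractive inequalities of
\cite{ekl,ekl2}.

\begin{theorem}[Evra, Kindler and Lifshitz {\cite[Theorem 1.14]{evkl}}]\label{thm:level}
Let $f:\Hom(V_0,W_0)\to\{0,1\}$ have mean at most $\kappa$ on every cell of order $d$, and
let $T\geq4$ be a power of $2$. Then
$$\|f^{=d}\|_2^2\leq q^{460d^2T}\,\E[f]\,\kappa^{1-2/T}.$$
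\end{theorem}

\begin{theorem}[Evra, Kindler and Lifshitz {\cite[Corollary 1.7]{evkl}}]\label{thm:global}
There is an absolute constant $\zeta_0>0$ such that, whenever $\dim W$ is sufficiently large
and $H_1,H_2,H_3\subset\SL(W)$ are $\zeta_0$-global, we have $H_3H_2H_1=\SL(W)$.
\end{theorem}

For cells $\sigma$ and $\sigma'$ of types $(I,J)$ and $(I',J')$, write
$\sigma\preceq\sigma'$ if $I\leq I'$, $J\leq J'$ and $\sigma'\subset\sigma$. We need the
following sampling lemma.

\begin{lem}\label{lem:sample}
Let $k$ and $1/c$ be bounded, where $0<c\leq1$, and let $k<\dim V_0,\dim W_0\leq n$. Suppose
that $P\subset\Hom(V_0,W_0)$ has density $\alpha\geq N^{-2}$, and has density
$\lesssim N^{cd}\alpha$ in every cell of order $d\leq k$. Let $\mathbf e$ be a random cell of
order $k$, which is allowed to be undefined on some event. Suppose that
$$\Pr[\sigma\preceq\mathbf e]\lesssim N^{-(1+4c)d}$$
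for every cell $\sigma$ of order $d$, where $1\leq d\leq k$. Then the probability that
$\mathbf e$ is defined and $P$ has density less than $\alpha/2$ in $\mathbf e$ is
$\lesssim N^{-c}$.
\end{lem}
\begin{proof}
Let $f=1_P$. Theorem~\ref{thm:level}, with a bounded $T\geq4/c$, gives
\begin{equation}\label{eq:weights}
\|f^{=r}\|_2^2\lesssim N^{2cr}\alpha^2\qquad(1\leq r\leq k).
\end{equation}
Let $\mathcal Y(I,J)=I\otimes W_0^*+V_0\otimes J$. On a cell $\sigma$ of type $(I,J)$, the
character $u_X$ has a constant value $u_X(\sigma)$ if $X\in\mathcal Y(I,J)$, and has mean
zero otherwise. The cells of type $(I,J)$ form a group dual to $\mathcal Y(I,J)$. If their
order is $d$, then there are at most $N^d$ of them, and every $X\in\mathcal Y(I,J)$ has rank
at most $d$.

For $X$ of rank $r\leq k$, let $I_X$ and $J_X$ be the $r$-dimensional subspaces with
$X\in I_X\otimes J_X$. Since $\mathcal Y(I,J)$ is the kernel of the map onto
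$(V_0/I)\otimes(W_0^*/J)$, we have $X\in\mathcal Y(I,J)$ if and only if
$X\in\mathcal Y(I\cap I_X,J\cap J_X)$. M\"obius inversion over pairs of subspaces of $I_X$
and $J_X$ therefore gives integers $m_X(I,J)$, with $|m_X(I,J)|\lesssim1$, such that
$$1[X\in\mathcal Y(I',J')]=\sum_{I\leq I',\ J\leq J'}m_X(I,J)\qquad\text{for all }I',J'.$$
Here $m_X(I,J)=0$ unless $I\leq I_X$, $J\leq J_X$ and $X\in\mathcal Y(I,J)$.

For a cell $\sigma$ of type $(I,J)$ and of order between $1$ and $k$, put
$$\Delta(\sigma)=\sum_{X\in\mathcal Y(I,J)\setminus\{0\}}m_X(I,J)\hat f(X)u_X(\sigma).$$
The density of $P$ in $\mathbf e$ is then $\alpha+\sum_{\sigma\preceq\mathbf e}\Delta(\sigma)$,
where the sum is over cells of positive order and has $\lesssim1$ terms. Each $X$
contributes to $\lesssim1$ types. Applying Parseval's identity to each type, and using
\eqref{eq:weights}, we obtain
$$\sum_{\sigma\text{ of order }d}|\Delta(\sigma)|^2\lesssim
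N^d\sum_{r=1}^d\|f^{=r}\|_2^2\lesssim N^{(1+2c)d}\alpha^2.$$
Consequently,
$$\E\sum_{\sigma\preceq\mathbf e}|\Delta(\sigma)|^2\lesssim
\sum_{d=1}^kN^{-(1+4c)d}N^{(1+2c)d}\alpha^2\lesssim N^{-2c}\alpha^2,$$
where the sum on the left is empty if $\mathbf e$ is undefined. The lemma follows from the
Cauchy--Schwarz and Markov inequalities.
\end{proof}

\section{Proof of Theorem~\ref{thm:restrict}}\label{sec:proof}

Apply Proposition~\ref{prop:reg}, and draw the three pairs $(P_i,\rho_i)$ independently. For
each possible value of $\rho_i$, fix a linear isomorphism $x_i$ from $R_i$ onto a complement
of $D_i$ in $\dom\rho_i$, and let $x_i'=\rho_ix_i$. Form the external direct sums
$$K'=\bigoplus_{i=1}^3(Z_i\oplus R_i),\qquad K=K'\oplus K_0,$$
where $\dim K_0^+=\dim(K')^-$ and $\dim K_0^-=\dim(K')^+$. By (a), $\dim K\leq26/c$.

We define random linear maps $t_1,t_2,t_3:K\to\widehat V$ by the following table. Each entry
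marked `fresh' is a uniformly random linear map, independent of everything else.
\begin{center}
\begin{tabular}{c|ccc}
 & $t_{i-1}$ & $t_i$ & $t_{i+1}$\\\hline
on $Z_i$ & $w_{i-1}$ & inclusion & $y_i$\\
on $R_i$ & fresh & $x_i$ & $x_i'$\\
on $K_0$ & fresh & fresh & fresh
\end{tabular}
\end{center}
Our aim is to find, for each $j$, many $a\in P_j$ with $at_j=t_{j+1}$.

Write $K=K_j\oplus K_j^c$, where
$$K_j=Z_j\oplus Z_{j+1}\oplus R_j,\qquad
K_j^c=Z_{j-1}\oplus R_{j-1}\oplus R_{j+1}\oplus K_0.$$
The map $t_j$ takes $K_j$ isomorphically onto $\dom\rho_j$, and $\rho_jt_j=t_{j+1}$ on
$K_j$. On the four summands of $K_j^c$, in the order above, we have
\begin{equation}\label{eq:outer}
t_j=(y_{j-1},\ x_{j-1}',\ \text{fresh},\ \text{fresh}),\qquad
t_{j+1}=(w_{j+1},\ \text{fresh},\ x_{j+1},\ \text{fresh}).
\end{equation}
Thus $\rho_j$, $t_j|_{K_j^c}$ and $t_{j+1}|_{K_j^c}$ are mutually independent.

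Let $b_j(k,k')=\langle t_jk,t_jk'\rangle$. Let $\mathcal G$ be the event that $t_1,t_2,t_3$
are injective, and that $b_1=b_2=b_3$ is a nondegenerate form on $K$.

\begin{claim}\label{claim:pairing}
$\Pr[\mathcal G]\gtrsim1$.
\end{claim}
\begin{proof}
We first consider the values of the $b_j$ that involve no fresh map. For any two of the six
summands of $K'$, there is at least one $j$ such that $t_j$ is fresh on neither. We need all
such $j$ to give the same pairing between the two summands. Since $\rho_j$ preserves the
form, $b_j=b_{j+1}$ on $K_j\times K_j$. This deals with the pairs $(Z_i,Z_i)$, $(Z_i,R_i)$,
$(Z_{i+1},R_i)$ and $(R_i,R_i)$, and shows that $b_i=b_{i+1}$ on $Z_i\times Z_{i+1}$. For
the pair $(R_i,R_{i+1})$ there is only one such $j$. The remaining requirements are, for
$i=1,2,3$,
\begin{align}
\langle y_{i-1}z,x_ir\rangle&=\langle w_{i+1}z,x_i'r\rangle
&&(z\in Z_{i-1},\ r\in R_i),\label{eq:c1}\\
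\langle w_{i-1}z,y_{i+1}z'\rangle&=\langle z,w_iz'\rangle
&&(z\in Z_i,\ z'\in Z_{i+1}).\label{eq:c2}
\end{align}
Fix bases of pure vectors, and keep the equations indexed by pairs of basis vectors of
opposite grades; the others are trivial. This gives a bounded number $e$ of equations over
$\F_q$. Write each as `left side minus right side equals zero'. We show that
\begin{equation}\label{eq:bias}
|\E\,\psi(\lambda)|\lesssim N^{-\eps/4}
\end{equation}
for every linear combination $\lambda$ of these differences whose coefficients are not all
zero.

Suppose first that $\lambda$ involves an equation \eqref{eq:c1} with index $i$. Those
equations contribute
$$\lambda_i=\sum_\nu\big(\langle y_{i-1}z_\nu,x_ir_\nu\rangle
-\langle w_{i+1}z_\nu,x_i'r_\nu\rangle\big),$$
where $z_\nu$ runs over the basis of $Z_{i-1}$, each $r_\nu\in R_i$ is pure of the opposite
grade to $z_\nu$, and some $r_\nu$ is nonzero. Condition on $(\omega_1,\omega_2,\omega_3)$.
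This fixes all the maps $y_j,w_j$ and leaves the three pieces independent, and the equations
\eqref{eq:c1} with index $j$ now depend only on the $j$th piece. Hence
$|\E\,\psi(\lambda)|\leq\E|\phi|$, where
$\phi=\E[\psi(\lambda_i)\mid\omega_1,\omega_2,\omega_3]$.

For fixed $\omega_i$, regard $\phi$ as a function of $(y_{i-1},w_{i+1})$. It is the Fourier
transform of the conditional law of the tuple $(x_ir_\nu,x_i'r_\nu)_\nu$. Its mean square
over uniformly random arguments is therefore the collision probability of that law. If
$r_\nu\neq0$, then $x_ir_\nu\notin D_i$, so this collision probability is at most
$$\max_{x\notin D_i,\ x'}\Pr[x\in\dom\rho_i,\ \rho_ix=x'\mid\omega_i],$$
with $x$ and $x'$ pure. The maps $y_{i-1}$ and $w_{i+1}$ are independent of each other and of
$\omega_i$. By (d), their joint law is $\lesssim\Lambda_+\Lambda_-$ times the uniform law.
Now (e) gives $\E|\phi|^2\lesssim N^{-\eps/2}$, and \eqref{eq:bias} follows.

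Otherwise $\lambda$ involves only equations \eqref{eq:c2}, including one with index $i$, say.
Fix $\omega_i$. Then $\lambda$ is the sum of a function of $\omega_{i-1}$, a function of
$\omega_{i+1}$, and a term
$$\sum_{\nu=1}^r\langle w_{i-1}z_\nu,y_{i+1}z_\nu'\rangle.$$
Here $r\geq1$, the $z_\nu$ are linearly independent pure vectors, so are the $z_\nu'$, and
$z_\nu'$ has the opposite grade to $z_\nu$. The tuples $(w_{i-1}z_\nu)_\nu$ and
$(y_{i+1}z_\nu')_\nu$ are independent, and lie in mutually dual spaces of size $N^r$. By
(d), they take each value with probability $\lesssim\Lambda_-N^{-r}$ and
$\lesssim\Lambda_+N^{-r}$ respectively. The Cauchy--Schwarz inequality and Parseval's
identity give
$$|\E\,\psi(\lambda)|\lesssim
\big(\Lambda_-N^{-r}\cdot\Lambda_+N^{-r}\cdot N^r\big)^{1/2}\lesssim N^{-\eps/4}.$$
This proves \eqref{eq:bias}. By Fourier inversion, all the equations hold simultaneously
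with probability at least $q^{-e}/2$.

We next check that $t_j$ is very likely to be injective on
$K_j\oplus Z_{j-1}\oplus R_{j-1}$, which is where it is not fresh. If it is not injective
there, then $t_jk\in\dom\rho_j$ for some nonzero pure $k\in Z_{j-1}\oplus R_{j-1}$. Given
$\rho_j$, there are $\lesssim1$ choices for $k$ and for the value of $t_jk$. If
$k\in Z_{j-1}$, then each has probability $\lesssim\Lambda_+/N\lesssim N^{-\eps/2}$, by (d).
If not, then $t_jk\in\im\rho_{j-1}\setminus\rho_{j-1}D_{j-1}$, and each has probability
$\lesssim N^{-pc/2}$, by (c).

So with probability $\gtrsim1$, the non-fresh parts of all three maps are injective and
determine a single form $b$ on $K'$. Extend $b$ to $K$ so that it vanishes on $K_0\times K_0$
and pairs $K_0$ perfectly with $K'$, each grade with the opposite one. Then $b$ is
nondegenerate. Now reveal the fresh values of each $t_j$, one pure basis vector at a time.
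The new vector must have prescribed pairings with the earlier vectors of the opposite grade.
These are linearly independent, so this has probability $\gtrsim1$. It must also avoid the
span of the earlier vectors, which fails with probability $\lesssim1/N$. As there are
boundedly many steps, the claim follows.
\end{proof}

\begin{claim}\label{claim:spread}
Let $J\leq K_j^c$ be a graded subspace of dimension $d\geq1$. Then the pair
$(t_j|_J,\,t_{j+1}|_J)$ takes each value with probability $\lesssim N^{-(1+4c)d}$.
\end{claim}
\begin{proof}
Put $c'=pc/2\leq1$ and $d_0=\dim(J\cap Z_{j-1})$. Let $d_1$ and $d_2$ be the dimensions of
the projections of $J$ to $R_{j+1}\oplus K_0$ and to $R_{j-1}\oplus K_0$ respectively. The
common kernel of the two projections is $J\cap Z_{j-1}$, so $d_1+d_2\geq d-d_0$.

Prescribe $t_j|_J$, and consult \eqref{eq:outer}. Whatever $\rho_{j-1}$ may be, the fresh
maps give the prescribed value with probability at most $N^{-d_1}$. On
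$J_1=J\cap(Z_{j-1}\oplus R_{j-1})$, which has dimension $d-d_1$, the map $t_j$ depends only
on $\rho_{j-1}$. By (d), its value on $J\cap Z_{j-1}$ is as prescribed with probability
$\lesssim\Lambda_+N^{-d_0}$. A complement of $J\cap Z_{j-1}$ in $J_1$ is mapped injectively
to a subspace of $\im\rho_{j-1}$ that meets $\rho_{j-1}D_{j-1}$ trivially, and (c) applies to
this subspace. Altogether, the probability is
$$\lesssim N^{-d_1}\min\big\{\Lambda_+N^{-d_0},\ N^{-c'(d-d_0-d_1)}\big\}.$$
The same bound holds for $t_{j+1}|_J$, with $d_2$ and $\Lambda_-$ in place of $d_1$ and
$\Lambda_+$. The two maps are independent, so we may multiply the bounds.

If $d_0\geq c'd/4$, then $d_0\geq1$, and we use the first term of each minimum. The product
is
$$\lesssim N^{-d-d_0+1-\eps/2}\leq N^{-d-\eps d_0/2}\leq N^{-d-\eps pcd/16}.$$
If $d_0<c'd/4$, we use the second term of each. The product is $\lesssim N^{-\theta}$, where
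$$\theta=(1-c')(d_1+d_2)+2c'(d-d_0)\geq(1+c')(d-d_0)\geq d+c'd/2.$$
Since $p\geq64/\eps$, both bounds are at most $N^{-(1+4c)d}$.
\end{proof}

On the event $\mathcal G$, the map $\sigma_j=t_{j+1}t_j^{-1}$ is defined on $t_j(K)$. It is
injective, preserves the form and extends $\rho_j$.

\begin{claim}\label{claim:dense}
The probability that $\mathcal G$ holds and the density of $P_j$ in $E(\sigma_j)$ is less
than half its density in $E(\rho_j)$ is $\lesssim N^{-c}$.
\end{claim}
\begin{proof}
Condition on $(P_j,\rho_j)$, and write $U=\dom\rho_j$. By a translation, identify
$E(\rho_j)$ with $\Hom(V_0,W_0)$, where $V_0=V/U^+$ and $W_0=\ker\rho_jU^-$. We verify the
hypotheses of Lemma~\ref{lem:sample}.

By (b) and \eqref{eq:size}, the density $\alpha$ of $P_j$ in this space satisfies
$\alpha\geq\mu_{\rho_j}(P_j)/(4q)\geq N^{-2}$. A cell of bounded order $d$ either misses $G$,
or equals $E(\tau)$ for a restriction $\tau$ of order $|\rho_j|+d$ that extends $\rho_j$. By
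(b), the density of $P_j$ in it is $\lesssim N^{cd}\alpha$.

Let $\mathbf e=E(\sigma_j)$ if $\mathcal G$ holds, and leave $\mathbf e$ undefined otherwise.
It is a cell of order $\dim K_j^c$ and of type
$$\big(t_j(K^+)/U^+,\ t_{j+1}(K^-)/\rho_jU^-\big).$$
Fix a cell $\sigma$ of order $d\geq1$ and an element $M\in\sigma$. If
$\sigma\preceq\mathbf e$, then there is a graded $J\leq K_j^c$ of dimension $d$ such that
$\sigma$ has type
$$\big((t_j(J^+)+U^+)/U^+,\ (t_{j+1}(J^-)+\rho_jU^-)/\rho_jU^-\big).$$
Given $\sigma$, this leaves $\lesssim1$ possibilities for $J$, for $t_j|_{J^+}$ and for
$t_{j+1}|_{J^-}$. The other values on $J$ are then determined, since $t_{j+1}k=Mt_jk$ for
$k\in J^+$, and $t_jk=(t_{j+1}k)\circ M$ for $k\in J^-$. The pair in
Claim~\ref{claim:spread} is independent of $(P_j,\rho_j)$, so
$\Pr[\sigma\preceq\mathbf e]\lesssim N^{-(1+4c)d}$. Lemma~\ref{lem:sample} now gives the
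claim.
\end{proof}

By Claims~\ref{claim:pairing} and~\ref{claim:dense}, for large $n$ there is an outcome in
$\mathcal G$ for which the event of Claim~\ref{claim:dense} fails for all three values of
$j$. Fix such an outcome. Each $E(\sigma_j)$ meets $P_j\subset G$, so $\sigma_j$ is a
restriction. By (b) and \eqref{eq:size},
\begin{equation}\label{eq:final}
\mu_{\sigma_j}(P_j)\geq\mu_{\rho_j}(P_j)/(8q)\gtrsim sN^{-9\gamma}.
\end{equation}

Let $U=t_1(K^+)$ and $W=\ker t_1(K^-)$. Since $b_1$ is nondegenerate, $V=U\oplus W$, and the
pointwise stabiliser of $t_1(K)$ in $G$ is $\SL(W)$. Also, $\dim U$ is bounded. Choose
$h_1=1$, $h_2\in C(\sigma_1)$ and $h_3\in C(\sigma_2)h_2$. Then $h_jt_1=t_j$ for each $j$, and
hence $h_{j+1}^{-1}C(\sigma_j)h_j=\SL(W)$. Define
$$H_j=h_{j+1}^{-1}\big(P_j\cap C(\sigma_j)\big)h_j\ \subset\ \SL(W)\cap h_{j+1}^{-1}g_jAh_j.$$

It remains to check that $H_j$ is $\zeta$-global. By \eqref{eq:final}, its density in
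$\End(W)$ is $\gtrsim sN^{-9\gamma}$, and so is at least $N^{-2}$. For $d>3/\zeta$ we have
$q^{\zeta d\dim W}\geq N^2$, and there is nothing to prove. Let $1\leq d\leq3/\zeta$, and
take a cell of order $d$ in $\End(W)$ that meets $\SL(W)$. Its intersection with $\SL(W)$ is
$h_{j+1}^{-1}C(\tau)h_j$, for a restriction $\tau$ of order $\dim K+d\leq26/c+3/\zeta$. By
(b), the density of $H_j$ in the cell is at most $2sN^\gamma$. The ratio of the two densities
is thus $\lesssim N^{10\gamma}\leq N^{\zeta/2}$, and so is less than $q^{\zeta\dim W}$ for
large $n$. This proves Theorem~\ref{thm:restrict}.\qed

\section{Extremal results}\label{sec:extremal}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps<1$ and $\zeta_0<1$. Let $g,h,k\in G$. Apply
Theorem~\ref{thm:restrict} with $\zeta=\zeta_0$, $g_1=h$, $g_2=g$ and $g_3=k^{-1}$, and let
$H_j\subset h_{j+1}^{-1}g_jAh_j$ be the resulting global sets. As $\dim W\geq n-k_0$ is
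large, Theorem~\ref{thm:global} gives
$$1\in H_3H_2H_1\subset h_1^{-1}\,(k^{-1}AgAhA)\,h_1.$$
Hence $k\in AgAhA$.
\end{proof}

The stabiliser of a line has density $(q-1)/(q^n-1)>q^{-n}$, so Theorem~\ref{thm:main} is
false with $\eps=0$. Finally, we show that it does not extend to three unrelated sets. The
construction is that of Kedlaya \cite{kedlaya}, in the three-set form used in \cite{klm},
applied to an affine subspace.

\begin{prop}
Let $n=3t$ with $t\geq3$. There are sets $A_1,A_2,A_3\subset G$, each of density at least
$q^{-t-2}/4$, such that $1\notin A_3A_2A_1$.
\end{prop}
\begin{proof}
Choose a subspace $U\leq V$ of dimension $2t+1$, a functional $\xi\in V^*$ that does not
vanish on $U$, and a nonzero vector $x\in V$. Put $T=\{u\in U:\xi(u)=1\}$ and
$$A_1=\{a:ax\in T\},\qquad A_2=\{a:aT\cap T=\emptyset\},\qquad A_3=\{a:a^{-1}x\in T\}.$$
If $a_3a_2a_1=1$ with $a_i\in A_i$, then $a_2$ maps $a_1x\in T$ to $a_3^{-1}x\in T$, which
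is impossible. The sets $A_1$ and $A_3$ have density $q^{2t}/(q^n-1)\geq q^{-t}$.

For each of the $q^{t-1}-1$ nonzero functionals $\varphi$ that vanish on $U$, let
$X_\varphi$ be the set of $a$ such that $\varphi\circ a=\xi$ on $U$. Then
$X_\varphi\subset A_2$, since $\varphi$ is $1$ on $aT$ and $0$ on $T$. Each $X_\varphi$ has
measure $\delta=q^{t-1}/(q^n-1)$. Two of these sets are disjoint if their functionals are
proportional, and otherwise meet in measure at most $2\delta^2$. The number
$\lambda=(q^{t-1}-1)\delta$ satisfies $q^{-t-2}/2\leq\lambda\leq1/2$. By
inclusion--exclusion, $\mu(A_2)\geq\lambda-\lambda^2\geq q^{-t-2}/4$.
\end{proof}

\begin{remark}
We have not tried to optimise $n_0(\eps)$. It would be interesting to know whether a density
of $q^{-n+O(1)}$ already forces $A^3=G$, and whether Theorem~\ref{thm:main} has analogues for
the alternating groups and the other classical groups.
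\end{remark}

\end{document}
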